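\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}
\newcommand{\oh}{\overline h}
\newcommand{\tu}{\widetilde u}
\newcommand{\hu}{\widehat u}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
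\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The size of the space of deformations of the Riemann hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hodge universality conjecture of Dubrovin--Liu--Yang--Zhang predicts that the tau-symmetric deformations of the Riemann hierarchy depend on $g$ parameters up to order~$\eps^{2g}$. This is known when the coefficient of the KdV dispersion is nonzero. We prove that, without this assumption, the number of parameters is $e^{2\pi\sqrt g/3}$ up to a factor polynomial in $g$. The same formula counts the functional parameters of Hamiltonian and of arbitrary deformations. The lower bound comes from a construction that turns invariants of a critical point of $u$ into hierarchies defined to all orders. It shows that asymptotically all first-order deformations with slightly more than $g/3$ factors are unobstructed, and it classifies completely the deformations that are sufficiently nonlinear. The upper bound comes from Pad\'e approximation of the Airy function.
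\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

The commuting flows
$$
\frac{\d u}{\d t_d}=\frac{u^d}{d!}u_x,\quad d\in\mbZ_{\ge 0},
$$
form the Riemann hierarchy. One deforms it by adding, at each order $\eps^m$, terms with $m+1$ derivatives, so that the flows still commute. The KdV, intermediate long wave and Volterra hierarchies all arise in this way. The question of this paper is how many deformations exist, up to changes of the dependent variable.

\medskip

The expected answer has been that there are few. Dubrovin, Liu, Yang and Zhang \cite{DLYZ16} conjectured that every nontrivial tau-symmetric deformation comes from Hodge integrals, which supply one new constant at each even order. Arsie, Lorenzoni and Moro \cite{ALM15} conjectured that dispersive conservation laws depend on one new function of $u$ at each even order. Related conjectures and results appear in \cite{Dub06,YZ23,BXY26}.

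\medskip

Buryak and Rossi \cite{BR25} showed that each tau-symmetric deformation has a unique generalized standard form, with first Hamiltonian $\int(u^3/6+a\eps^2u_x^2+\cdots)dx$. They also realized the conjectured parameters by double ramification hierarchies. Hern\'andez Iglesias \cite{HI26} then proved that these exhaust the deformations with $a\ne0$. For $a=0$ the conjecture of \cite{DLYZ16} asserts that the deformation is trivial. This case is deferred in \cite{HI26} to a separate paper.

\medskip

We determine the size of the whole space of deformations, and find that the locus $a\ne 0$ is a very small part of it. Let $\cX_{2g}$ be the Zariski closure of the set of truncations at order $\eps^{2g}$ of standard forms \emph{that are integrable to all orders}. The locus $a\ne0$ has dimension $g$. In Theorem~\ref{theorem:dimension} we prove that
$$
g^{-C}e^{\frac{2\pi}{3}\sqrt g}\le\dim\cX_{2g}\le g^Ce^{\frac{2\pi}{3}\sqrt g}
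$$
for an absolute constant $C$ and all large $g$. By Theorem~\ref{theorem:functional}, the same bounds hold for the number of arbitrary functions that enter Hamiltonian deformations, deformations by conservation laws, and general deformations at order $\eps^{2g}$.

\medskip

The main difficulty is to integrate first-order deformations, since each must pass infinitely many obstructions. Theorem~\ref{theorem:almost all} shows that asymptotically all of them do, in the following range. Among the first-order deformations of order $\eps^{2g}$ whose monomials have $g-d$ factors, where $d\le\frac23g-10\sqrt g\log g$, there is an unobstructed linear subspace of dimension $(1-o(1))p(d)$. The whole space has dimension at most $p(d)$, the number of partitions of~$d$. In a smaller range we obtain an exact classification. By Theorem~\ref{theorem:classification}, the standard forms whose monomials $u_\lambda$ all satisfy $3l(\lambda)\ge|\lambda|+9$ form an affine space, with $\sum_{3d\le g-9}p(d)$ free parameters at order $\eps^{2g}$.

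\medskip

Our starting point is quasi-triviality \cite{Dub06,LZ06}: a deformation can be removed by a transformation with poles at $u_x=0$. The residue of such a pole is a function of the germ of $u$ at a critical point. For a first-order deformation this function is conserved by the Riemann flows, and so it is a polynomial in the coefficients of the Laplace integral $\int e^{-u/\hbar}dx$. The Laplace integral still makes sense, and is still conserved, after the transformation. This lets us deform the hierarchy and its conserved residue together, by solving one differential equation. Counting the admissible residues is a problem about two colliding critical points. Its treatment is modelled on the way the Faber--Zagier relations arise from the $A_2$ singularity \cite{PPZ15,Jan18}, although we use no result on moduli of curves.

\medskip

Section~\ref{section:preliminaries} introduces residues and invariants. Section~\ref{section:construction} contains the construction and the exact classification. Section~\ref{section:counting} contains the counting results.

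\medskip

\noindent{\bf Notation and conventions.}
\begin{itemize}
\item We write $u_j:=\d_x^ju$, and $u_\lambda:=\prod_iu_{\lambda_i}$ for a partition $\lambda$ of size $|\lambda|$ with $l(\lambda)$ parts.
\item We use the classical estimates $p(n)\le e^{\pi\sqrt{2n/3}}$ and $p(n)\sim e^{\pi\sqrt{2n/3}}/(4\sqrt3\,n)$ \cite{HR18}.
\item The letter $f$ denotes a polynomial in $u$, and $f_d:=u^d/d!$.
\end{itemize}

\section{Preliminaries}\label{section:preliminaries}

\subsection{Deformations and standard forms}

We use the formal calculus of \cite{BR25}, extended by poles at $u_1=0$.
\begin{itemize}
\item Let $\cA:=\mbC[[u]][u_1,u_2,\ldots]$ and $\cB:=\cA[u_1^{-1}]$. The spaces of functionals are $\Lambda:=\cA/(\d_x\cA+\mbC)$ and $\cL:=\cB/(\d_x\cB+\mbC)$.

\item A subscript $m$ selects the part of degree $m$, where $\deg u_j=j$. A superscript $c$ selects the elements with constant coefficients, that is, those not containing $u$. The \emph{length} of a monomial in $\cB^c$ is the sum of its exponents.

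\item An element $Mu_1^{-r}+O(u_1^{1-r})$, with $r\ge1$ and $M\ne0$ free of $u_1$, has \emph{pole order} $r$ and \emph{leading coefficient} $M$. Its $x$-derivative has pole order $r+1$ and leading coefficient $-ru_2M$. Hence $\d_xb\in\cA$ implies $b\in\cA$, and $\Lambda\subset\cL$.

\item For $X,Y\in\cB$, put $D_X:=\sum_j(\d_x^jX)\frac{\d}{\d u_j}$ and $[X,Y]:=D_XY-D_YX$. For $G,K\in\cL$, put $X_K:=\d_x\frac{\delta K}{\delta u}$ and $\{G,K\}:=D_{X_K}G$. Then $[X_K,X_G]=X_{\{G,K\}}$.

\item The Riemann Hamiltonians are $R_d:=\int f_{d+2}\,dx$, so that $X_{R_d}=f_du_1$.
\end{itemize}

A \emph{deformation} is a sequence of commuting flows $Q_d\in f_du_1+\prod_{m\ge1}\eps^m\cA_{m+1}$. A \emph{Miura transformation} sends $u$ to an element of $u+\prod_{m\ge 1}\eps^m\cA_m$. The Hamiltonian deformations we construct have the form $Q_d=X_{\oh_d}$ with $\oh_d\in R_d+\prod_{m\ge 1}\eps^m\Lambda_m$. In particular, they are systems of conservation laws. Such a deformation is tau-symmetric exactly when $\d\oh_1/\d u=\oh_0$ \cite[Remark~3.3]{BR25}.

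\medskip

Let $S_2:=\mbC u_1^2$. For $m\ge3$, let $S_m$ be the span of the $u_\lambda$ with $|\lambda|=m$, $l(\lambda)\ge2$, $\lambda_1=\lambda_2$ and all $\lambda_i\ge2$. The map $S_m\to\Lambda_m$ is injective. By \cite[Theorem~3.8]{BR25}, each class of tau-symmetric deformations under normal Miura transformations contains exactly one hierarchy $Q_d=X_{\oh_d}$ with
\begin{equation}\label{eq:standard}
\oh_1=R_1+\sum_{m\ge2}\eps^m\int h^{[m]}dx,\qquad h^{[m]}\in S_m,\qquad h^{[2]}=au_1^2.
\end{equation}
The hierarchy is determined by $\oh_1$. We call \eqref{eq:standard} a \emph{standard form}, dropping the word ``generalized'' used in \cite{BR25}.

We also need the way this form is reached when the Poisson operator is already $\d_x$. For $m=3,4,\ldots$ one applies $\exp(\eps^mD_{X_K})$, with $K\in\Lambda^c_{m-1}$ chosen so that adding $\{R_1,K\}$ to the term of order $m$ moves it into $S_m$. Here $K$ depends linearly on that term, and a component of length $l$ contributes to $K$ a component of length $l-1$.

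\subsection{Poles and residues}

Define operators on $\cB$ by
$$
\cD_f:=D_{fu_1}-f\d_x,\qquad L_fX:=[fu_1,X]=\cD_fX-f'u_1X,\qquad L:=L_u.
$$
They commute with multiplication by functions of $u$. The $L_f$ commute with each other, and $\int LX\,dx=\{\int X\,dx,R_1\}$. The next lemma is the usual first step in the proof of quasi-triviality, cf.~\cite{LZ06}.

\begin{lemma}\label{lemma:L}
For $m\ge2$, the map $L\colon\cB_m\to\cB_{m+1}$ is bijective. It preserves constancy of coefficients, and it raises both the length and the highest exponent of $u_1$ by exactly one. If $X\in\cB_m$ and $LX\in\cA$, then $X$ has pole order at most $m$.
\end{lemma}
\begin{proof}
We have $\cD_uu_1=u_1^2$ and $\cD_uu_j=(j+1)u_1u_j+\sum_{i=2}^{j-1}\binom jiu_iu_{j+1-i}$ for $j\ge2$. Thus $L=L'+L''$ with the following properties. The operator $L'$ multiplies a monomial $u_1^ju_\lambda$ of degree $m$, where all $\lambda_i\ge2$, by $(m+l(\lambda)-1)u_1$. The operator $L''$ preserves $j$ and lowers $\sum(\lambda_i-2)$ by one. So $L^{-1}=\sum_{n\ge0}(-L'^{-1}L'')^nL'^{-1}$ is a finite sum on each element. On $\cA_{m+1}$ only the terms with $n\le m-1$ contribute.
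\end{proof}

Let $\cJ:=\mbC[[u]][u_2^{\pm1},u_3,u_4,\ldots]$, and consider the universal germ at a simple critical point,
$$
U(x):=u+\sum_{j\ge2}u_j\frac{x^j}{j!}.
$$
Substituting $U$ into $b\in\cB$ gives $b[U]\in\cJ((x))$. Its coefficient of $x^{-1}$ is denoted by $\Res b$. This defines a map $\Res\colon\cL\to\cJ$ that lowers the degree by one. For $\rho\in\cJ$ with $u_2\rho$ polynomial in $u_2$, we have $\Res(u_2\rho/u_1)=\rho$.

For $X\in\cA$, define a derivation $\nabla_X$ of $\cJ$ by $\nabla_XU=X[U]-c_XU'$, where $c_X\in\cJ$ is chosen to cancel the term linear in $x$. By the chain rule,
\begin{equation}\label{eq:nabla}
\nabla_X(b[U])=(D_Xb)[U]-c_X\,\d_x(b[U]),\qquad \nabla_X\Res b=\Res D_Xb.
\end{equation}
For $X=fu_1$ we have $c_X=f$, and $\nabla_X$ is $\cD_f$ reduced modulo $u_1$.

\begin{lemma}\label{lemma:residue}{\ }
\begin{enumerate}
\item For $b\in\cB$, we have $\Res b=0$ if and only if $b\in\cA+\d_x\cB$. The same holds with constant coefficients.
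\item If $K\in\cL_m$, $m\ge2$, and $X_K\in\cA$, then $\Res K=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\it 1}. The ``if'' part is clear. Let $b\notin\cA+\d_x\cB$. Choose it in its class with minimal pole order $r$, and let $M$ be its leading coefficient. If $r=1$, then $\Res b=M/u_2\ne0$. If $r\ge2$, then $u_2\nmid M$, since otherwise subtracting a total derivative would lower $r$. The substitution $x=u_2\xi$ gives $U'=u_2^2(\xi+u_3\xi^2/2+O(u_2))$. Hence
$$
\Res b=u_2^{1-2r}\left(\binom{-r}{r-1}\Big(\frac{u_3}{2}\Big)^{r-1}M+O(u_2)\right)\ne0.
$$

{\it 2}. Varying $U$ by a rescaling of $x$ gives $(m-1)\Res K=\Res_{x=0}\big(xU'\,\frac{\delta K}{\delta u}[U]\big)dx$. The right-hand side vanishes because $\frac{\delta K}{\delta u}\in\cA$.
\end{proof}

\subsection{Invariants of a critical point}

An element of $\cJ$ is an \emph{invariant} if it is killed by $\nabla_{fu_1}$ for all $f$.

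\medskip

For $\phi\in\cJ((x))$, define $\int\phi\,e^{-U/\hbar}dx$ as usual, by expanding around $e^{-u/\hbar-u_2x^2/2\hbar}$ and using
$$
\int x^{2n}e^{-u_2x^2/2\hbar}dx:=\sqrt{\frac{2\pi\hbar}{u_2}}\,(2n-1)!!\Big(\frac{\hbar}{u_2}\Big)^n,\qquad\int x^{2n+1}e^{-u_2x^2/2\hbar}dx:=0.
$$
We use these rules for \emph{all} $n\in\mbZ$, extending $(2n-1)!!$ by its recursion. The recursion shows that integrals of $x$-derivatives vanish, and that derivations of $\cJ$ can be applied under the integral sign.

Let $s$ be a formal parameter. A \emph{perturbed germ} is a series $V\in U+s\cJ((x))[[s]]$. Expanding in $s$, we define $v(V),v_2(V),w_k(V)\in\cJ[[s]]$ by
\begin{equation}\label{eq:Laplace}
\int e^{-V/\hbar}dx=\sqrt{\frac{2\pi\hbar}{v_2(V)}}\,\exp\Big(-\frac{v(V)}{\hbar}+\sum_{k\ne-1,0}w_k(V)\hbar^k\Big).
\end{equation}
For $V=U$ we get $v=u$, $v_2=u_2$, and elements $w_k:=w_k(U)$ that vanish for $k<0$. For $k\ge1$, $w_k$ has constant coefficients, degree $0$ and length $-k$, and
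\begin{equation}\label{eq:triangular}
w_k=-\frac{(2k+1)!!}{(2k+2)!}\frac{u_{2k+2}}{u_2^{k+1}}+(\text{terms in }u_2^{\pm1},u_3,\ldots,u_{2k+1}).
\end{equation}
For example, $w_1=(5u_3^2-3u_2u_4)/(24u_2^3)$. We give $w_k$ the \emph{weight} $k$.

\begin{lemma}\label{lemma:conservation}
Let $\nabla$ be an $s$-linear derivation of $\cJ[[s]]$ with $\nabla V=(f(V)-c)V'$, where $c\in\cJ[[s]]$. Then $\nabla$ kills $v(V)$, $v_2(V)$ and all $w_k(V)$. The same holds modulo any power of $s$.
\end{lemma}
\begin{proof}
We have $\nabla e^{-V/\hbar}=\d_x\big((\sum_j\hbar^jf^{(j)}(V)-c)e^{-V/\hbar}\big)$, so $\nabla$ kills \eqref{eq:Laplace}.
\end{proof}

\begin{proposition}\label{proposition:invariants}
The ring of invariants is $\mbC[[u]][u_2^{\pm1},w_1,w_2,\ldots]$. In particular, there are no nonzero invariants of odd degree.
\end{proposition}
\begin{proof}
The listed elements are invariants by Lemma~\ref{lemma:conservation}. By \eqref{eq:triangular}, $\cJ$ is a polynomial ring over the listed ring in the variables $u_3,u_5,\ldots$. Write $\nabla_{fu_1}=\sum_{k\ge1}\frac{f^{(k)}(u)}{k!}\nabla_k$, where $\nabla_kU=(U-u)^kU'$. An invariant is killed by each $\nabla_k$. The derivation $\nabla_k$ kills $u_j$ for $j\le2k$ and sends $u_{2k+1}$ to a nonzero multiple of $u_2^{k+1}$. Hence $u_{2k+1}$ cannot be the highest odd variable occurring in an invariant.
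\end{proof}

\section{Deformations with vanishing dispersion}\label{section:construction}

\subsection{First-order deformations}

In our notation, the conjecture of Dubrovin, Liu, Yang and Zhang reads as follows.

\begin{conjecture}[{\cite[Conjecture~6.1]{DLYZ16}}]\label{conjecture:DLYZ}
In a standard form \eqref{eq:standard}:
\begin{enumerate}
\item $h^{[m]}=0$ for odd $m$;
\item if $a=0$, then all $h^{[m]}$ vanish;
\item if $a\ne0$, then $a$ and the coefficients of $u_2^g$, $g\ge2$, determine all $h^{[m]}$.
\end{enumerate}
\end{conjecture}

For $a\ne0$ this is proved in \cite{HI26}. We now study the general case.

\begin{definition}
Let $m\ge3$. A \emph{first-order deformation} is an element $h\in S_m$ such that for every $d$ there is $G_d\in\Lambda_m$ with $\{R_1,G_d\}+\{\int h\,dx,R_d\}=0$. These elements form a vector space $\sT_m$, graded by length. We call $h$ \emph{unobstructed} if $R_1+\eps^m\int h\,dx$ is the truncation of a standard form.
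\end{definition}

If two standard forms agree modulo $\eps^m$, then their terms of order $m$ differ by an element of~$\sT_m$. For $h\in S_m$, the functional $K_h:=-\int L^{-1}h\,dx\in\cL^c_{m-1}$ satisfies $\{R_1,K_h\}=\int h\,dx$. Put $\rho(h):=\Res K_h$.

\begin{proposition}\label{proposition:first order}{\ }
\begin{enumerate}
\item Every $K\in\cL_{m-1}$ with $\{R_1,K\}=\int h\,dx$ has residue $\rho(h)$.
\item The linear map $h\mapsto\rho(h)$ is injective.
\item We have $\sT_m=0$ for odd $m$. If $h\in\sT_{2g}$ has length $g-d$, then $\rho(h)=u_2^{g-1}F(w_1,w_2,\ldots)$, where $F$ is homogeneous of weight $d$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\it 1}. Suppose that $G\in\cL$ has degree at least $2$ and $\{R_1,G\}=0$. Then $LX_G=0$, so $X_G=0$ by Lemma~\ref{lemma:L}, and $\Res G=0$ by Lemma~\ref{lemma:residue}. Apply this to $G=K-K_h$.

{\it 2}. If $\rho(h)=0$, then $X:=X_{K_h}$ lies in $\cA$ by Lemma~\ref{lemma:residue}. The element $LX=-\d_x\frac{\delta h}{\delta u}$ does not contain $u_1$. By Lemma~\ref{lemma:L} this forces $X=0$, and so $h=0$.

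{\it 3}. By the Jacobi identity, $G_d-\{R_d,K_h\}$ commutes with $R_1$, so its residue vanishes. Hence $\nabla_{f_du_1}\rho(h)=\Res\{K_h,R_d\}=0$. Thus $\rho(h)$ is an invariant with constant coefficients. Its degree is $m-2$, and its length is one less than that of $h$. Apply Proposition~\ref{proposition:invariants}.
\end{proof}

\subsection{Integration to all orders}

Fix $N\ge3$. Assign to the variables the values
$$
\nu_N(u):=0,\qquad\nu_N(u_1):=2,\qquad\nu_N(u_2):=1,\qquad\nu_N(u_j):=\min(0,N-j)\quad(j\ge3).
$$
Extend $\nu_N$ additively to monomials, and to sums by taking the infimum. An element of $\cJ$ with $\nu_N\ge0$ contains no negative powers of $u_2$. On Laurent polynomials in $u_2,\ldots,u_N$, the function $\nu_N$ is simply the order in $u_2$.

\begin{theorem}\label{theorem:construction}
Let $\rho=\sum_{g\ge1}\eps^{2g}\rho_g$, where $\rho_g$ is an invariant of degree $2g-2$ with $\nu_N(\rho_g)\ge2N+2$. To each such $\rho$ one can associate a Hamiltonian deformation $\oh_d(\rho)$ of the Riemann hierarchy, with the following properties.
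\begin{enumerate}
\item We have $\oh_d(0)=R_d$. If $\rho-\rho'=\eps^{2g}\theta+O(\eps^{2g+2})$, then
$$
\oh_d(\rho)-\oh_d(\rho')=\eps^{2g}\Big\{R_d,\int\frac{u_2\theta}{u_1}dx\Big\}+O(\eps^{2g+2}).
$$
\item If $\rho$ has constant coefficients, then the deformation is tau-symmetric.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\nu=\nu_N$, and treat $\eps$ and $s$ as constants with $\nu=0$. By Proposition~\ref{proposition:invariants}, $\rho$ is an expression in $u,u_2,w_1,w_2,\ldots$. For a perturbed germ $V$, let $\rho(V)$ be the result of replacing these by $v(V),v_2(V),w_1(V),w_2(V),\ldots$.

We look for a continuous automorphism $\Phi$ of $\cB[[\eps,s]]$ such that
\begin{equation}\label{eq:flow}
\frac{\d\Phi}{\d s}=D_{X_K}\circ\Phi,\qquad\Phi|_{s=0}=\mathrm{id},\qquad K:=\int\frac{u_2\,\rho(V)}{u_1}dx,\qquad V:=\Phi(u)[U].
\end{equation}
The value of $\Phi$ modulo $s^{n+1}$ determines $K$ modulo $s^{n+1}$, which in turn determines $\Phi$ modulo~$s^{n+2}$. The recursion can continue as long as $\rho(V)$ has no pole at $u_2=0$. Steps 1 and~2 show that it never has one. Step 3 shows that $\Phi$ produces polynomial Hamiltonians.

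\medskip

\emph{Step 1: an estimate for perturbed germs.} Put $\nu(x):=1$ and $\nu(\hbar):=3$. We claim that
\begin{equation}\label{eq:estimate}
\nu(V-U)\ge N\quad\Longrightarrow\quad\nu(\rho(V))\ge\nu(\rho).
\end{equation}
We have $\nu((U-u)/\hbar)\ge0$. Gaussian integration replaces $x^2$ by a multiple of $\hbar/u_2$, which has the same value of $\nu$. Hence the logarithm of $\int e^{-V/\hbar}dx\big/\int e^{-U/\hbar}dx$ has $\nu\ge N-3\ge0$. Comparing with \eqref{eq:Laplace}, we get
\begin{equation}\label{eq:close}
\nu(v(V)-u)\ge N,\qquad\nu(v_2(V)-u_2)\ge N-2,\qquad\nu(w_k(V)-w_k)\ge N-3-3k.
\end{equation}

We now replace $V$ by a germ without poles that has the same $v$, $v_2$ and $w_k$ for $k\ge1$. Set $\hu:=v(V)$, $\hu_2:=v_2(V)$, and $\hu_j:=u_j$ for odd $j\ge3$. Using \eqref{eq:triangular}, choose $\hu_4,\hu_6,\ldots$ successively so that $w_k(\hu_2,\hu_3,\ldots)=w_k(V)$. We prove by induction that $\nu(\hu_j-u_j)\ge N-j$. This holds for $j=0,2$ by \eqref{eq:close}.

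Let $V_k$ be the germ $U$ with $u_2,\ldots,u_{2k}$ replaced by $\hu_2,\ldots,\hu_{2k}$. By the induction hypothesis $\nu(V_k-U)\ge N$, so \eqref{eq:close} applies to $V_k$ as well as to $V$. By \eqref{eq:triangular}, $\hu_{2k+2}-u_{2k+2}$ is a constant multiple of $\hu_2^{k+1}(w_k(V)-w_k(V_k))$. It therefore has $\nu\ge(k+1)+(N-3-3k)=N-2k-2$, as required.

Since $N-j\ge\nu(u_j)$, the substitution $u_j\mapsto\hu_j$ does not decrease $\nu$ on polynomials. It sends the polynomial $\rho$ to $\rho(V)$. This proves \eqref{eq:estimate}.

\medskip

\emph{Step 2: the recursion does not stop.} Suppose that $\nu(\rho(V))\ge2N+2$ modulo $s^n$. Then the density of $K$ has $\nu\ge2N+1$ modulo $s^n$. The operator $\d_x$ lowers $\nu$ by at most $1$, and $\nu(u_j)+j\le N$ for all $j$. So $\frac{\delta}{\delta u}$ lowers $\nu$ by at most $N$, and $\nu(X_K)\ge N$. Then $\nu(\d_x^jX_K)\ge N-j\ge\nu(u_j)$, so $D_{X_K}$ does not decrease $\nu$. By \eqref{eq:flow}, $\nu(\Phi(u)-u)\ge N$ modulo $s^{n+1}$.

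The substitution $b\mapsto b[U]$ does not decrease $\nu$ either. Indeed, $\nu(\d_x^jU)\ge\nu(u_j)$, and $U'=u_2x(1+O(x))$ with the last factor having $\nu\ge0$. Thus $\nu(V-U)\ge N$ modulo $s^{n+1}$. By \eqref{eq:estimate}, $\nu(\rho(V))\ge2N+2$ modulo $s^{n+1}$. By induction, \eqref{eq:flow} has a unique solution, and $\Res K=\rho(V)$.

\medskip

\emph{Step 3: polynomiality.} The automorphism $\Phi$ commutes with $\d_x$. For $G\in\cL$ we have
\begin{equation}\label{eq:Poisson}
D_{X_{\Phi(G)}}=\Phi\circ D_{X_G}\circ\Phi^{-1},
\end{equation}
because both sides solve $\d_sZ=[D_{X_K},Z]$ and agree at $s=0$. Hence the functionals $H_d:=\Phi(R_d)$ commute with each other. We claim that they lie in $\Lambda[[\eps,s]]$.

Suppose that $H_d$ is polynomial modulo $s^n$, which is true for $n=1$. Work modulo $s^n$, and put $X:=X_{H_d}$ and $\tu:=\Phi(u)$. By \eqref{eq:Poisson}, $D_X\tu=f_d(\tu)\d_x\tu$. As $X$ is polynomial, \eqref{eq:nabla} applies and gives $\nabla_XV=(f_d(V)-c_X)V'$. By Lemma~\ref{lemma:conservation}, $\nabla_X\rho(V)=0$. Therefore
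$$
\Res\frac{\d H_d}{\d s}=\Res\{H_d,K\}=-\Res D_XK=-\nabla_X\rho(V)=0\pmod{s^n}.
$$
By Lemma~\ref{lemma:residue}, $H_d$ is polynomial modulo $s^{n+1}$. This proves the claim.

\medskip

\emph{Step 4: conclusion.} By induction, the coefficient of $s^n$ in $\Phi$ is divisible by $\eps^{2n}$. So we may put $\oh_d(\rho):=H_d|_{s=1}$. If we set $\deg\eps=\deg x=-1$ and $\deg\hbar=\deg s=0$, then $V$, $\rho(V)$ and $X_K$ have degrees $0$, $-2$ and $0$. Hence $\oh_d(\rho)\in R_d+\prod_{m\ge 1}\eps^m\Lambda_m$. Part 1 follows from the lowest order of \eqref{eq:flow}.

If $\rho$ has constant coefficients, then by induction so do $\Phi(u)-u$ and $K$. Then $\Phi$ commutes with $\d/\d u$, and $\d\oh_1/\d u=\Phi(R_0)|_{s=1}=\oh_0$. This is Part 2.
\end{proof}

\begin{corollary}\label{corollary:standard}
Let $\rho$ and $\rho'$ be as in Part 1 of the theorem, with constant coefficients. Then the standard forms of $\oh_d(\rho)$ and $\oh_d(\rho')$ agree modulo $\eps^{2g}$. At order $2g$ they differ by the element $h\in\sT_{2g}$ with $\rho(h)=\theta$.
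\end{corollary}
\begin{proof}
The steps of the reduction below order $2g$ are the same for both hierarchies. After the step at order $2g$, the difference is $\{R_1,\int\frac{u_2\theta}{u_1}dx+K'\}$ with $K'\in\Lambda^c$. Apply Proposition~\ref{proposition:first order}.
\end{proof}

\subsection{Classification of strongly nonlinear deformations}

Call a standard form \emph{strongly nonlinear} if every monomial $u_\lambda$ occurring in the $h^{[m]}$ satisfies $3l(\lambda)\ge|\lambda|+9$. This forces $a=0$.

\begin{theorem}\label{theorem:classification}
Strongly nonlinear standard forms are in bijection with sequences of polynomials $F_g(w_1,w_2,\ldots)$, $g\ge9$, where all monomials of $F_g$ have weight at most $(g-9)/3$. The sequence $(F_g)$ corresponds to the standard form of $\oh_d(\rho)$, with $N=3$ and $\rho=\sum_g\eps^{2g}u_2^{g-1}F_g$.
\end{theorem}
\begin{proof}
On monomials with constant coefficients, $\nu_3$ equals three times the length minus the degree. So $\nu_3(u_2^{g-1}F)=g-1-3d$ for $F$ of weight $d$, and Theorem~\ref{theorem:construction} applies to $\rho$.

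If $K$ has a density in $\cB^c$ with $\nu_3\ge7$, then $\{R_1,K\}$ has one with $\nu_3\ge9$, and $D_{X_K}$ does not decrease $\nu_3$. So the flow of $K$ preserves the set of functionals $R_1+\int h\,dx$ with $h$ of constant coefficients and $\nu_3(h)\ge9$. By Step 2 this applies to the flow \eqref{eq:flow}. It also applies to each step of the reduction to standard form, where $K$ has length and degree one less than the term it corrects. Hence the standard form of $\oh_d(\rho)$ is strongly nonlinear. The correspondence is injective by Corollary~\ref{corollary:standard}.

For surjectivity, suppose that a strongly nonlinear standard form agrees with that of $\oh_d(\rho)$ modulo $\eps^m$. The difference at order $m$ is an element $h\in\sT_m$ with $\nu_3(h)\ge9$. If $h\ne0$, then Proposition~\ref{proposition:first order} gives $m=2g$ and $\rho(h)=u_2^{g-1}F$, where the weights $d$ occurring in $F$ satisfy $3(g-d)\ge2g+9$. Adding $F$ to $F_g$ removes the difference, by Corollary~\ref{corollary:standard}. We conclude by induction on $m$.
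\end{proof}

\begin{remark}
Since $L(u_2^g/u_1)=(3g-2)u_2^g$, the simplest of these hierarchies has the standard form $\oh_1=\int(u^3/6-25\eps^{18}u_2^9+\cdots)dx$. In particular, Part 2 of Conjecture~\ref{conjecture:DLYZ} is false.
\end{remark}

\section{The number of parameters}\label{section:counting}

\subsection{Polynomial invariants and the Airy function}

Let $\sP_{g,d}$ be the space of polynomials $F(w_1,w_2,\ldots)$, homogeneous of weight $d$, such that $u_2^gF\in\mbC[u_2,u_3,\ldots]$. Put $\sP_g:=\bigoplus_d\sP_{g,d}$. This space is identified with the polynomial invariants of degree $2g$ with constant coefficients.

\medskip

For the germ $z^2/2+z^3/3$, define series $A(\zeta)=1+\frac56\zeta+\cdots$ and $y(\zeta)=-\zeta-5\zeta^2-\cdots$ by
$$
\int e^{-(z^2/2+z^3/3)/\zeta}dz=\sqrt{2\pi\zeta}\,A(\zeta),\qquad\int z\,e^{-(z^2/2+z^3/3)/\zeta}dz=\sqrt{2\pi\zeta}\,A(\zeta)y(\zeta).
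$$
Put $e_{2k+1}:=\zeta^ky$ for $k\ge0$ and $e_{2k}:=\zeta^k$ for $k\ge1$. Introduce variables $\xi_n$, $n\ge1$, of \emph{order} $\lfloor3n/2\rfloor$. For a polynomial $F(w_1,w_2,\ldots)$, let $\widehat F(\xi_1,\xi_2,\ldots)$ be the polynomial obtained by the substitution
$$
\sum_{k\ge1}w_k\zeta^k=\log A(\zeta)+\log\Big(1+\sum_{n\ge1}\xi_ne_n\Big).
$$

\begin{lemma}\label{lemma:criterion}
A polynomial $F$ of weight $d$ lies in $\sP_{g,d}$ if and only if every monomial of $\widehat F$ has order at least $3d-g$.
\end{lemma}
\begin{proof}
Consider the germs over $\mbC[[\tau]]$ given by $U=\tau z^2/2+z^3/3$ and $x=\int_0^z\phi\,dz$, where $\phi\in\mbC[[\tau,z]]$ is a unit. Their coefficients $u_j$ lie in $\mbC[[\tau]]$, and $u_2$ is $\tau$ times a unit. At $\tau=0$, the sequence $(u_3,u_4,\ldots)$ takes all values with $u_3\ne0$. Hence an element of $\mbC[u_2^{\pm1},u_3,\ldots]$ is a polynomial exactly when its values on all these germs lie in $\mbC[[\tau]]$.

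Divide $\phi$ with remainder by $U_z=z^2+\tau z$, use $\int U_z\chi\,e^{-U/\hbar}dz=\hbar\int\chi_z\,e^{-U/\hbar}dz$, and repeat. This gives
$$
\int\phi\,e^{-U/\hbar}dz=\int(\alpha+\beta z)e^{-U/\hbar}dz,\qquad\alpha=\sum_{k\ge0}\alpha_k\hbar^k,\quad\beta=\sum_{k\ge0}\beta_k\hbar^k,
$$
with $\alpha_k,\beta_k\in\mbC[[\tau]]$ and $\alpha_0$ a unit. Every such pair occurs: take $\phi=\sum_k\Psi^k(\alpha_k+\beta_kz)$, where $\Psi\chi:=U_z\int_0^z\chi\,dz$. Rescaling $z$ by $\tau$, we obtain
$$
\exp\sum_{k\ge1}w_k\hbar^k=A(\zeta)\,\frac{\alpha+\tau\beta\,y(\zeta)}{\alpha_0},\qquad\zeta=\hbar/\tau^3.
$$
So the value of $u_2^gF$ is a unit times $\tau^{g-3d}\widehat F(\xi)$, where $\xi_{2k}=\tau^{3k}\alpha_k/\alpha_0$ and $\xi_{2k+1}=\tau^{3k+1}\beta_k/\alpha_0$. Each $\xi_n$ is an arbitrary element of $\tau^{\lfloor3n/2\rfloor}\mbC[[\tau]]$, and the lemma follows.
\end{proof}

\begin{remark}
The monomials in the $\xi_n$ are indexed by partitions with no part congruent to $2$ modulo $3$. These partitions, the series $A$ and the threshold $3d-g$ are familiar from the Faber--Zagier relations in the tautological ring of $\mathcal M_g$, see \cite{PPZ15}.
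\end{remark}

The next lemma says that the diagonal Pad\'e approximants of $y$ are normal. We prove it by the classical argument for solutions of Riccati equations.

\begin{lemma}\label{lemma:Pade}
For every $n\ge1$, the series $e_1,\ldots,e_n$ form a basis of $\zeta\mbC[[\zeta]]/(\zeta^{n+1})$.
\end{lemma}
\begin{proof}
Integration by parts shows that the normalized moments of $z^2$, $z^3$ and $z^4$ are $-y$, $\zeta+y$ and $2\zeta y-\zeta-y$. Differentiating the definition of $y$ then gives
\begin{equation}\label{eq:Riccati}
6\zeta^2y'=y^2+y+\zeta+2\zeta y.
\end{equation}
For $y=-\sum_{j\ge1}c_j\zeta^j$ this means $c_1=1$ and $c_{j+1}=(6j-2)c_j+\sum_{i=1}^jc_ic_{j+1-i}$. So $y$ is the only power series solution without constant term, and it diverges.

A nontrivial linear relation would give $P+Qy=O(\zeta^{n+1})$, with polynomials satisfying $P(0)=0$, $\deg P\le\lfloor n/2\rfloor$, $\deg Q\le\lfloor(n-1)/2\rfloor$ and $Q\ne0$. The polynomial
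$$
6\zeta^2(PQ'-P'Q)-P^2+PQ-\zeta Q^2+2\zeta PQ
$$
has degree at most $n$. Substituting $P=-Qy+O(\zeta^{n+1})$ and using \eqref{eq:Riccati} shows that it is $O(\zeta^{n+1})$, so it vanishes. Then $-P/Q$ solves \eqref{eq:Riccati} and vanishes at $\zeta=0$. Hence $y$ is rational, which contradicts its divergence.
\end{proof}

\begin{proposition}\label{proposition:polynomial}{\ }
\begin{enumerate}
\item The space $\sP_{g,d}$ is cut out by at most $W^3e^{\frac{2\pi}3\sqrt W}$ linear equations, where $W:=\max(3d-g,0)$.
\item If $d>2g/3$, then $\sP_{g,d}=0$. Consequently $\dim\sP_g\le g\,e^{\frac{2\pi}3\sqrt g}$ for $g\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
{\it 1}. A monomial of order less than $W$ is specified by the exponent of $\xi_1$, which is less than $W$, and by two partitions, recording the variables $\xi_{2k}$ and $\xi_{2k+1}$ with $k\ge1$. Their sizes $i,j$ satisfy $i+j<W/3$. Now use Lemma~\ref{lemma:criterion} and $p(i)p(j)\le e^{\pi\sqrt{4(i+j)/3}}$.

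{\it 2}. Let $0\ne F\in\sP_{g,d}$. Write $\sum w_k\zeta^k=\log A+\sum\sigma_k\zeta^k$, and let $F_0(\sigma)$ be the nonzero part of $F$ of lowest ordinary degree in the $\sigma_k$. All its monomials have weight at most $d$. The part of $\widehat F$ of that ordinary degree is obtained from $F_0$ by the linear substitution $\sum\sigma_k\zeta^k=\sum\xi_ne_n$.

By Lemma~\ref{lemma:Pade}, there are linear forms $\eta_n$ in $\sigma_1,\ldots,\sigma_n$ that become $\xi_n+(\text{terms in }\xi_j,\ j>n)$ under this substitution. The forms $\eta_1,\ldots,\eta_n$ are independent, so they span the same space as $\sigma_1,\ldots,\sigma_n$. Therefore $F_0=\sum_\mu c_\mu\eta_\mu$ over partitions with $|\mu|\le d$. Among those with $c_\mu\ne0$, choose one for which $\xi_\mu$ has minimal order. Since the order of $\xi_n$ increases strictly with $n$, the monomial $\xi_\mu$ occurs in $\widehat F$. Lemma~\ref{lemma:criterion} gives $3d-g\le\sum_i\lfloor3\mu_i/2\rfloor\le3d/2$, that is, $d\le2g/3$. Finally, $\dim\sP_g\le\sum_{d\le2g/3}p(d)$.
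\end{proof}

\subsection{Almost all first-order deformations are unobstructed}

Let $\sT_{g,d}\subset\sT_{2g}$ be the part of length $g-d$. By Proposition~\ref{proposition:first order}, $\dim\sT_{g,d}\le p(d)$.

\begin{theorem}\label{theorem:almost all}
For $0\le d\le\frac23g-10\sqrt g\log g$, the space $\sT_{g,d}$ contains a linear subspace of dimension $(1-o(1))p(d)$ all of whose elements are unobstructed. Here $o(1)\to0$ as $g\to\infty$, uniformly in $d$.
\end{theorem}
\begin{proof}
Put $k_0:=\lceil\sqrt g\log g\rceil$, $N:=2k_0+2$ and $g':=g-2N-3$. Let $\mathsf F_{g,d}$ be the space of those $F\in\sP_{g',d}$ that involve only $w_1,\ldots,w_{k_0}$. For such $F$, the invariant $\theta:=u_2^{g-1}F$ is a polynomial in $u_2,\ldots,u_N$ divisible by $u_2^{2N+2}$. So $\nu_N(\theta)\ge2N+2$. Corollary~\ref{corollary:standard}, applied to $\rho=\eps^{2g}\theta$ and $\rho'=0$, gives an unobstructed $h\in\sT_{2g}$ with $\rho(h)=\theta$. By Proposition~\ref{proposition:first order}, the elements $h$ obtained in this way form a subspace of $\sT_{g,d}$ isomorphic to $\mathsf F_{g,d}$.

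By the Erd\H{o}s--Lehner theorem \cite{EL41}, the largest part of almost every partition of $d$ is asymptotic to $\frac{\sqrt{6d}}{2\pi}\log d$ as $d\to\infty$. Hence, uniformly in $d\le g$, there are $(1-o(1))p(d)$ monomials of weight $d$ in $w_1,\ldots,w_{k_0}$. This is trivial for $d\le k_0$, and otherwise $d$ tends to infinity with $g$.

It remains to count the equations. There are none unless $W:=3d-g'>0$. In that case, for large $g$,
$$
\sqrt{3d/2}-\sqrt W\ge\frac{g'-3d/2}{2\sqrt g}\ge5\log g.
$$
Since $p(d)$ is at least a positive constant times $d^{-1}e^{\frac{2\pi}3\sqrt{3d/2}}$, Proposition~\ref{proposition:polynomial} bounds the number of equations by $O(g^{4-10\pi/3})\,p(d)=o(p(d))$.
\end{proof}

Take the largest admissible $d$ in the theorem. Then $\sqrt{3d/2}=\sqrt g-O(\log g)$, so for an absolute constant $C$ and all large $g$,
\begin{equation}\label{eq:lower}
\dim\mathsf F_{g,d}\ge g^{-C}e^{\frac{2\pi}3\sqrt g}.
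\end{equation}

\subsection{The upper bound and the dimension theorem}

We prove the upper bound for arbitrary deformations. For $m\ge2$, put
$$
\sV_m:=\{X\in\cB_m\mid L_fX\in\cA\text{ for all }f\}\big/\cA_m.
$$
By Lemma~\ref{lemma:L}, its elements have pole order at most $m$. Expand $L_f$ in the derivatives of $f$. The defining conditions then become linear equations with constant coefficients, so $\sV_m=\mbC[[u]]\otimes\sV_m^c$.

Suppose that two deformations agree modulo $\eps^m$, and let $\delta Q_d$ be their difference at order $m$. Commutativity gives $L\,\delta Q_d=L_{f_d}\delta Q_1$. Hence $\delta Q_d=L_{f_d}X$ for $X:=L^{-1}\delta Q_1$. We call the image of $X$ in $\sV_m$ the \emph{difference class}. It vanishes exactly when a Miura transformation $u\mapsto u+O(\eps^m)$ makes the two deformations agree modulo $\eps^{m+1}$.

\begin{proposition}\label{proposition:upper}
With $g:=\lceil m/2\rceil$, we have $\dim\sV^c_m\le g^2\dim\sP_g$. Moreover, $\dim\sT_{2g}\le\dim\sV^c_{2g}$ for $g\ge2$.
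\end{proposition}
\begin{proof}
Let $X\in\sV_m^c$ have pole order $r\ge1$ and leading coefficient $M$. The coefficient of $u_1^{-r}$ in $L_fX$ is $\nabla_{fu_1}M$, so $M$ is an invariant. Its degree is $m+r$, so $r\equiv m\pmod2$. The residue of $X$ is an invariant too, because $L_fX=D_{fu_1}X-\d_x(fX)$.

Suppose that $\Res X=0$. By Lemma~\ref{lemma:residue}, $X\equiv\d_xE$ modulo $\cA$, where $E\in\cB^c$ is unique modulo $\cA$. The element $E$ has pole order $r-1\ge1$ and leading coefficient $-M/((r-1)u_2)$. In particular, $u_2$ divides $M$. The identities
$$
L_f(\d_xE)=\d_x(\cD_fE),\qquad L_f(u_1E)=u_1\cD_fE
$$
show first that $\cD_fE\in\cA$, and then that $\psi X:=u_1E$ lies in $\sV_m^c$. Thus $\psi$ is a linear map, defined on elements with zero residue, that lowers the pole order by two.

Let $m=2g$. All residues vanish, since their degree $m-1$ is odd. Applying $\psi$ repeatedly shows that $M/u_2^{r/2}$ is a polynomial invariant of degree $2g$. Filtering by the pole order $r\in\{2,4,\ldots,2g\}$ gives $\dim\sV^c_{2g}\le g\dim\sP_g$.

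For $g\ge2$, let $\sR_g$ be the space of invariants of the form $\Res K$ with $K\in\cL^c_{2g-1}$. For such $K$, the brackets $\{K,R_d\}$ have zero residue and so are polynomial. Hence $X_K\in\sV^c_{2g}$. By Lemma~\ref{lemma:residue}, the assignment $\Res K\mapsto X_K$ is a well-defined injection $\sR_g\to\sV^c_{2g}$. By Proposition~\ref{proposition:first order}, $\sT_{2g}$ injects into $\sR_g$.

Finally, let $m=2g-1\ge3$. Pole orders are odd, and a simple pole has nonzero residue. So for $X\ne0$ there is a first $k<g$ with $\Res\psi^kX\ne0$. Filtering by $k$ gives $\dim\sV^c_m\le g\dim\sR_g\le g^2\dim\sP_g$.
\end{proof}

Recall that $\cX_m\subset\bigoplus_{j\le m}S_j$ is the Zariski closure of the set of truncations of standard forms.

\begin{theorem}\label{theorem:dimension}
There is a constant $C$ such that, for all large $g$,
$$
g^{-C}e^{\frac{2\pi}3\sqrt g}\le\dim\cX_{2g}\le g^Ce^{\frac{2\pi}3\sqrt g}.
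$$
\end{theorem}
\begin{proof}
By Theorem~\ref{theorem:almost all} and \eqref{eq:lower}, $\cX_{2g}$ contains a linear space of the required dimension.

For the upper bound, let $\cY_m\subset\bigoplus_{j\le m}S_j$ be the set of truncated Hamiltonians $\oh_1$ for which every $R_d$ extends to a functional commuting with $\oh_1$ modulo $\eps^{m+1}$. By Lemma~\ref{lemma:L}, the map $\{R_1,\cdot\}$ is injective on $\Lambda_j$ for $j\ge1$. Fixing left inverses, we can compute the only candidate for the extension order by order, as a polynomial in the coefficients of $\oh_1$. So $\cY_m$ is Zariski closed, and it contains $\cX_m$. For $m\ge3$, the nonempty fibres of $\cY_m\to\cY_{m-1}$ are translates of $\sT_m$. By Propositions~\ref{proposition:first order}, \ref{proposition:polynomial} and~\ref{proposition:upper},
$$
\dim\cX_{2g}\le1+\sum_{j=2}^g\dim\sT_{2j}\le g^4e^{\frac{2\pi}3\sqrt g}.\qedhere
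$$
\end{proof}

\begin{remark}
By \cite[Theorem~3.9]{BR25} and \cite[Corollary~1.3]{HI26}, the truncations of standard forms with $a\ne0$ form a family of dimension $g$. Hence, for large $g$, the variety $\cX_{2g}$ is reducible, and a general element of the linear space above is not a limit of Hodge hierarchies.
\end{remark}

Without tau-symmetry the constants are replaced by functions of $u$, and their number obeys the same bounds.

\begin{theorem}\label{theorem:functional}{\ }
\begin{enumerate}
\item For $m\ge2$, the difference class at order $\eps^m$ of two arbitrary deformations lies in a free $\mbC[[u]]$-module of rank at most $g^3e^{\frac{2\pi}3\sqrt g}$, where $g=\lceil m/2\rceil$.
\item For large $g$, there is a family of Hamiltonian deformations, trivial modulo $\eps^{2g}$, that depends on at least $g^{-C}e^{\frac{2\pi}3\sqrt g}$ arbitrary elements of $\mbC[[u]]$. No two of its members are Miura equivalent, even modulo $\eps^{2g+1}$.
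\end{enumerate}
\end{theorem}
\begin{proof}
Part 1 follows from Propositions~\ref{proposition:polynomial} and~\ref{proposition:upper}.

For Part 2, let $F_1,\ldots,F_n$ be a basis of the space in \eqref{eq:lower}. Apply Theorem~\ref{theorem:construction} to $\rho=\eps^{2g}\theta$, where $\theta=u_2^{g-1}\sum_ic_i(u)F_i$ and $c_i\in\mbC[[u]]$. The difference class of this deformation and the Riemann hierarchy is $-X_K$, with $K=\int\frac{u_2\theta}{u_1}dx$. By Lemma~\ref{lemma:residue}, this class determines $\theta$.

A Miura transformation relating two members preserves the Riemann hierarchy modulo $\eps^{2g}$. Since $L$ is injective in degrees at least $2$, it is the composition of $\exp(\eps D_{c(u)u_1})$, for some $c\in\mbC[[u]]$, with a transformation $u\mapsto u+O(\eps^{2g})$. The first factor preserves the Riemann hierarchy exactly, and neither factor changes the difference class. So the two members coincide.
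\end{proof}

\medskip

\noindent{\bf Conclusions and future directions.} We have determined the size of the space of deformations, but have classified its points only in the strongly nonlinear case. In particular, we do not know which first-order deformations with fewer than about $g/3$ factors are unobstructed. It is also open whether the hierarchies of Theorem~\ref{theorem:construction} are double ramification hierarchies, as the universality principle of \cite{BR25} would suggest. In the tau-symmetric case they would have to come from partial CohFTs whose degree zero part vanishes in genus one. The appearance of the Faber--Zagier series in Lemma~\ref{lemma:criterion} suggests that this question is tied to the completeness of the Faber--Zagier relations.

\end{document}
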